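# Finding a Cycle Through $k$ Specified Elements Faster than $2^k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A cycle in an undirected graph is a *Steiner cycle* if it passes through $k$ specified vertices and edges. Since the 2012 algorithm of Björklund, Husfeldt, and Taslaman, the best running time for finding one has been $2^k\,\mathrm{poly}(n)$. We show that the base 2 is not optimal: a randomized algorithm finds a shortest Steiner cycle in time $1.9997^k\,\mathrm{poly}(n)$. The same bound holds for systems of disjoint paths between two vertex sets.

## 1 Introduction

Let $G=(V,E)$ be a simple undirected graph on $n$ vertices with edge lengths $\ell\colon E\to\{0,\dots,W\}$, where $W\ge1$. Let $K\subseteq V\cup E$ be a set of $k$ *specified* elements. All paths and cycles in this paper are simple. We study the **Steiner Cycle** problem, also known as $K$-Cycle or $T$-Cycle: does some cycle of $G$ contain all of $K$, and if so, which is a shortest one? The cycle may contain any number of other vertices, so its size is not bounded in terms of $k$.

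**Cycles through specified elements.** For fixed $k$, existence can be decided by the disjoint paths algorithm of Robertson and Seymour [12]. Kawarabayashi [9] made the dependence on $k$ doubly exponential. Björklund, Husfeldt, and Taslaman [4] reduced it to $2^k$. They sum over walks with random weights from a field of characteristic 2, in which the non-simple walks cancel.

Wahlström [14] obtained the same bound from a sum of $2^k$ determinants, and he used it to compress an instance into a matrix of order $O(k)$. Fomin et al. [7] and Eiben, Koana, and Wahlström [6] extended these methods to systems of disjoint paths. All of these algorithms spend a factor of at least $2^k$.

**The $2^k$ barrier.** For $K=V$, Björklund's Hamiltonicity algorithm [3] is faster. The general problem, however, contains *directed* Hamiltonicity on $k$ vertices: replace each vertex $v$ by a specified edge $v^-v^+$ and each arc $uv$ by an edge $u^+v^-$.

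The bound $2^k$ for this special case was beaten only recently, by Koana and Kumabe [10]. Subexponential algorithms for directed Hamiltonicity [1, 11] and for undirected paths on a given number of vertices [2] have followed. These running times depend on the total number of vertices of the solution, and thus give no bound in terms of $|K|$. We also see no way to apply them to Wahlström's matrix. It represents the instance only through cancellations, which need not survive when entries are deleted or reweighted.

The work closest to ours is the recent algorithm [5] that counts Hamiltonian cycles in $n$-vertex digraphs, and perfect matchings in $2n$-vertex graphs, in time $2^{n-\Omega(n)}$. We take the following idea from it: set aside a small part of the summation variables, group the assignments of the others by Hamming distance, and treat nearby assignments as low-rank updates of one another. We carry this out for sums of determinants, by passing a shrinking table of minors down a forest built from Hamming codes.

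### 1.1 Results

Section 2 reduces Steiner Cycle to a problem about disjoint paths through specified edges. In Section 3 we evaluate a sum of $2^k$ determinants with $1.9997^k\,\mathrm{poly}(n)$ operations, provided that each summation variable controls a matrix of rank at most two. In Section 4 we deduce that a shortest Steiner cycle can be found in randomized time $1.9997^k\,\mathrm{poly}(n,W)$. The gain in the base is small, and we have chosen the parameters to keep the calculation short.

## 2 From cycles to paths through specified edges

It is convenient to solve a more general problem. Let $S,T\subseteq V$ be disjoint nonempty sets of equal size. An *$(S,T)$-linkage* is a set of $|S|$ vertex-disjoint paths, each with one end in $S$ and the other in $T$. Its length is the total length of its edges.

**Problem 1 (Covering Linkage).** Given $G,\ell,S,T$, and $K$, find a shortest $(S,T)$-linkage that contains every element of $K$, if one exists.

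**Observation 1.**

(a) *Steiner Cycle reduces to $|E|$ instances of Covering Linkage with at most $k$ specified elements each.*

(b) *In Covering Linkage we may assume that all specified elements are edges. This adds at most $2k$ vertices and does not increase $k$.*

*Proof.* (a) Try every edge $uv$ as an edge of the cycle. Delete it, put $S=\{u\}$ and $T=\{v\}$, and remove $u$, $v$, and $uv$ from $K$.

(b) Every linkage covers $S\cup T$, so we drop these vertices from $K$. Subdivide each specified edge $e$ into edges of lengths $\ell(e)$ and $0$, and specify the new vertex instead of $e$.

Then replace each specified vertex $w$ by two copies, joined by a specified edge of length 0. Replace each old edge by edges of the same length between all copies of its two ends. A linkage through the specified vertices lifts to a linkage of equal length through the new edges. Contracting the new edges gives the converse. ∎

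## 3 Summing $2^k$ determinants

Let $\mathbb F$ be a finite field of characteristic 2. We write $M[R,C]$ for the submatrix of $M$ with rows $R$ and columns $C$. The empty matrix has determinant 1.

**Theorem 1.** *Let $A,B_1,\dots,B_k$ be $N\times N$ matrices over $\mathbb F$, where $|\mathbb F|>N$ and every $B_i$ has rank at most two. There is a randomized algorithm that either computes*

$$
\sum_{X\subseteq\{1,\dots,k\}}\det\Bigl(A+\sum_{i\in X}B_i\Bigr) \tag{1}
$$

*or reports failure. It fails with probability at most $N(N+1)2^k/|\mathbb F|$. It uses $1.9997^k\,\mathrm{poly}(N)$ operations and stores $1.003^k\,\mathrm{poly}(N)$ field elements.*

We begin with an outline. Put

$$
L=\lfloor k/4098\rfloor,\qquad b=3L,\qquad m=k-b\ \ge\ 4095L .
$$

The indices $1,\dots,b$ are *inner*, and the other $m$ are *outer*. For $y\in\{0,1\}^m$, let

$$
A_y=A+\sum_{i=1}^m y_iB_{b+i}.
$$

We visit all $2^m$ vectors $y$. For each of them we need a sum of $2^b$ determinants, one for every set of inner indices. We compute this inner sum directly for only a few $y$, together with a table that describes how it reacts to changes of low rank. All other inner sums are derived from these tables, at an average cost of about $1.602^b$.

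Until Section 3.5, we assume that every $A_y$ is invertible.

### 3.1 The inner sum

For $i\le b$, factor $B_i=U_iV_i^{\mathsf T}$ with $N\times2$ matrices $U_i,V_i$. Let $\mathbf U=(U_1\cdots U_b)$ and $\mathbf V=(V_1\cdots V_b)$, and define the $2b\times2b$ matrix

$$
M_y=\mathrm{Id}+\mathbf V^{\mathsf T}A_y^{-1}\mathbf U .
$$

For $Z\subseteq\{1,\dots,b\}$, let $P(Z)=\bigcup_{i\in Z}\{2i-1,2i\}$.

**Lemma 1.**

(a) *For all $y$ and $Z$,*
$$\det\Bigl(A_y+\sum_{i\in Z}B_i\Bigr)=\det A_y\cdot\det M_y[P(Z),P(Z)].$$

(b) *If $y$ and $y'$ differ in at most one position, then $M_{y'}-M_y$ has rank at most two.*

*Proof.* (a) Let $\mathbf U_Z$ and $\mathbf V_Z$ consist of the columns of $\mathbf U$ and $\mathbf V$ indexed by $P(Z)$. The matrix on the left is $A_y+\mathbf U_Z\mathbf V_Z^{\mathsf T}$. By the identity $\det(\mathrm{Id}+CD)=\det(\mathrm{Id}+DC)$, its determinant is
$$\det A_y\cdot\det(\mathrm{Id}+\mathbf V_Z^{\mathsf T}A_y^{-1}\mathbf U_Z).$$

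(b) We have
$$M_{y'}-M_y=\mathbf V^{\mathsf T}A_{y'}^{-1}(A_y-A_{y'})A_y^{-1}\mathbf U,$$
and $A_y-A_{y'}$ has rank at most two. ∎

### 3.2 Tables of minors

Let $M$ be a $2b\times2b$ matrix. For $I,J\subseteq\{1,\dots,2b\}$ with $|I|=|J|$, define

$$
\tau_M(I,J)=\sum_{Z:\ I\cup J\subseteq P(Z)}\det M[P(Z)\setminus I,\ P(Z)\setminus J]. \tag{2}
$$

The *table of order $h$* of $M$ consists of these values for $|I|=|J|\le h$. By Lemma 1(a), the sum (1) equals

$$
\sum_{y\in\{0,1\}^m}\det A_y\cdot\tau_{M_y}(\emptyset,\emptyset). \tag{3}
$$

In the end we therefore need only the tables of order 0. The higher orders serve to move from one matrix to another.

**Lemma 2.** *For all vectors $u,v\in\mathbb F^{2b}$,*

$$
\tau_{M+uv^{\mathsf T}}(I,J)=\tau_M(I,J)+\sum_{p\notin I,\ q\notin J}u_pv_q\,\tau_M(I\cup\{p\},J\cup\{q\}). \tag{4}
$$

*Proof.* Fix $Z$ with $I\cup J\subseteq P(Z)$, and put $R=P(Z)\setminus I$ and $C=P(Z)\setminus J$. Expand the determinant of $(M+uv^{\mathsf T})[R,C]$ by linearity in the rows. A term that takes two rows from $uv^{\mathsf T}$ vanishes. Since signs play no role in characteristic 2, we get

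$$
\det\bigl((M+uv^{\mathsf T})[R,C]\bigr)=\det M[R,C]+\sum_{p\in R,\ q\in C}u_pv_q\det M[R\setminus\{p\},C\setminus\{q\}].
$$

Now sum over $Z$. A pair $p\notin I$, $q\notin J$ occurs precisely for those $Z$ with $I\cup J\cup\{p,q\}\subseteq P(Z)$. This gives (4). ∎

Let $s(h)$ be the number of entries in a table of order $h$. Gaussian elimination writes a matrix of rank at most two as a sum of two matrices of the form $uv^{\mathsf T}$. Lemma 1(b) and two applications of (4) thus yield the following.

**Corollary 1.** *Let $h\ge2$, and let $y$ and $y'$ differ in at most one position. From the table of order $h$ of $M_y$, the table of order $h-2$ of $M_{y'}$ can be computed with $s(h)\,\mathrm{poly}(N,k)$ operations.* ∎

For every $0<\lambda\le1$, the binomial theorem gives

$$
s(h)\le\Bigl(\sum_{i\le h}\binom{2b}{i}\Bigr)^2\le\Bigl(\lambda^{-h}\sum_{i=0}^{2b}\binom{2b}{i}\lambda^i\Bigr)^2=\lambda^{-2h}(1+\lambda)^{12L}. \tag{5}
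$$

### 3.3 A forest of Hamming codes

The binary Hamming code of length $4095=2^{12}-1$ is the kernel of the matrix whose columns are the nonzero vectors of $\mathbb F_2^{12}$ [8]. Every binary word of this length is at distance at most one from exactly one codeword. In particular, a fraction $1/4096$ of all words are codewords.

Choose $L$ disjoint *blocks* of 4095 outer positions each. For $0\le j\le L$, let $Y_j$ be the set of vectors $y\in\{0,1\}^m$ whose first $j$ blocks are codewords. Then

$$
Y_0=\{0,1\}^m,\qquad |Y_j|=2^m\cdot4096^{-j}.
$$

We form a forest whose nodes at level $j$ are the pairs $(j,y)$ with $y\in Y_j$. For $j\ge1$, the children of $(j,y)$ are the 4096 nodes $(j-1,y')$ in which $y'$ arises from $y$ by changing at most one position of block $j$. Every node below level $L$ has exactly one parent, by the stated property of the code. Hence the roots are the nodes at level $L$, and every vector in $\{0,1\}^m$ occurs at exactly one leaf.

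The algorithm traverses this forest depth-first. At a node $(j,y)$, it computes $\det A_y$ and $M_y$ by Gaussian elimination. It then computes the table of order $2j$ of $M_y$:

- At a root, it evaluates every entry directly from (2).
- At any other node, it applies Corollary 1 to the table of the parent.

At each leaf, it adds the corresponding term of (3) to a running total. The final total is the sum (1).

### 3.4 Runtime and space

We omit factors polynomial in $N$ and $k$, which include the cost of addressing table entries.

For $1\le j\le L$, the tables at level $j-1$ cost $|Y_{j-1}|\,s(2j)$ operations in total. By (5) with $\lambda=1/8$, this is at most

$$
2^m\,4096^{-(j-1)}\cdot4096^{j}\,(9/8)^{12L}\ \le\ 4096\cdot2^m\cdot4.11^L,
$$

since $(9/8)^{12}=4.1098\ldots$

The tables at the roots cost $|Y_L|\,2^b\,s(2L)$ operations. By (5) with $\lambda=1/2$, this is at most

$$
2^{m-12L}\cdot2^{3L}\cdot2^{4L}(3/2)^{12L}=2^m\bigl(3^{12}/2^{17}\bigr)^L\ \le\ 2^m\cdot4.06^L .
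$$

We have $2^m=2^k8^{-L}$, $\ 4.11/8<e^{-0.66}$, and $L>k/4098-1$. The total cost is therefore of order

$$
2^k(4.11/8)^L\ \le\ e^{0.66}\bigl(2e^{-0.66/4098}\bigr)^k=O(1.99968^k).
$$

The traversal stores $O(L+1)$ tables at a time. By (5) with $\lambda=1$, each has at most $4096^L\le1.0021^k$ entries. Rounding the two bases up to $1.9997$ and $1.003$ absorbs the factors polynomial in $k$.

### 3.5 Singular matrices

To remove the assumption that all $A_y$ are invertible, replace $A$ by $A+\sigma\,\mathrm{Id}$. The sum (1) becomes a polynomial in $\sigma$ of degree at most $N$. We evaluate it at $N+1$ distinct random elements of $\mathbb F$ and interpolate its value at $\sigma=0$. If we meet a singular matrix $A_y+\sigma\,\mathrm{Id}$, we report failure.

For each $y$, the polynomial $\det(A_y+\sigma\,\mathrm{Id})$ is monic of degree $N$. At most $N2^k$ values of $\sigma$ can therefore cause a failure, and we choose one of them with probability at most $(N+1)N2^k/|\mathbb F|$. This proves Theorem 1. ∎

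## 4 Randomized algorithm for Steiner Cycle

**Theorem 2.** *Steiner Cycle and Covering Linkage can be solved by a Monte Carlo algorithm in time $1.9997^k\,\mathrm{poly}(n,W)$ and space $1.003^k\,\mathrm{poly}(n,W)$. Every solution that it returns is feasible. If a solution exists, it returns a shortest one with probability at least $1/2$.*

Independent repetitions reduce the error probability exponentially.

By Observation 1, it suffices to treat Covering Linkage with $K=\{e_1,\dots,e_k\}\subseteq E$. We encode the linkages in a determinant, in which unwanted cycles cancel against their reversals. This encoding is Wahlström's [14], following [3, 4], adapted here to lengths and several paths.

Take a variable $x_e$ for every edge, a variable $t_i$ for every specified edge, and one variable $z$. The *weight* of an edge is

$$
w_e=\begin{cases}t_i\,x_e\,z^{\ell(e)}&\text{if }e=e_i,\\ x_e\,z^{\ell(e)}&\text{if }e\notin K.\end{cases}
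$$

Let $D$ be the square matrix of order $N=n-|S|$ with rows indexed by $V\setminus T$ and columns indexed by $V\setminus S$. Its entry $(u,v)$ is $w_{uv}$ if $uv\in E$, it is 1 if $u=v$, and it is 0 otherwise. Let $\Phi(x,z)$ be the coefficient of the monomial $t_1t_2\cdots t_k$ in $\det D$, computed in characteristic 2.

**Lemma 3.**

(a) *If no $(S,T)$-linkage contains $K$, then $\Phi$ is the zero polynomial.*

(b) *Otherwise, the least exponent of $z$ in $\Phi$ is the length $\ell^*$ of a shortest such linkage. The coefficient of $z^{\ell^*}$ is a nonzero polynomial in $x$ of degree at most $N$.*

The proof is in Appendix A.1.

### 4.1 Evaluating the polynomial

The variable $t_i$ occurs in at most two entries of $D$. Once $x$ and $z$ are given values in $\mathbb F$, we can therefore write

$$
D=A+\sum_{i=1}^k t_iB_i,\qquad \operatorname{rank}B_i\le2 .
$$

With one more variable $t$, consider

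$$
\Psi(t)=\sum_{X\subseteq\{1,\dots,k\}}\det\Bigl(A+\sum_{i\in X}tB_i\Bigr).
$$

A monomial $t_1^{a_1}\cdots t_k^{a_k}$ of $\det D$ contributes $t^{a_1+\dots+a_k}$ once for every $X\supseteq\{i:a_i>0\}$. The number of such sets $X$ is even unless all $a_i$ are positive. Among the surviving monomials, only $t_1\cdots t_k$ has degree $k$. Hence the coefficient of $t^k$ in $\Psi$ is the value of $\Phi$.

A *test* now proceeds as follows.

1. Choose every $x_e$ independently and uniformly from $\mathbb F$.
2. Use Theorem 1 to evaluate $\Psi$ at all combinations of $N+1$ values of $t$ and $NW+1$ values of $z$.
3. Interpolate to obtain $\Phi(x,z)$ as a polynomial in $z$. This is possible because $\Psi$ has degree at most $N$ in $t$ and at most $NW$ in $z$.
4. Return the least exponent with a nonzero coefficient, or "no solution" if there is none.

### 4.2 Runtime and error probability

A test makes $(N+1)(NW+1)$ calls to the algorithm of Theorem 1. If none of them fails, then by Lemma 3 the test can err only when the coefficient of $z^{\ell^*}$ vanishes at the chosen $x$. A nonzero polynomial of degree at most $N$ vanishes at a uniformly random point with probability at most $N/|\mathbb F|$ [13]. The test thus fails or errs with probability at most

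$$
\frac{N+(N+1)(NW+1)\cdot N(N+1)2^k}{|\mathbb F|}\ \le\ \frac{9n^4W2^k}{|\mathbb F|}.
$$

At most $n^2$ tests suffice to find a shortest linkage (Appendix A.3). We take $|\mathbb F|\ge2^{k+5}n^6W$, so that all tests are correct with probability at least $1/2$. An operation in a field of this size takes polynomial time (Appendix A.2). The time and space bounds follow from Theorem 1. This proves Theorem 2. ∎

## 5 Conclusion

We have shown that Steiner Cycle can be solved in time $c^k\,\mathrm{poly}(n)$ for some $c<2$. Since directed Hamiltonicity has subexponential algorithms, the main remaining question is whether $2^{o(k)}\,\mathrm{poly}(n)$ is possible. Our method does not come close to this: it visits every assignment of the outer indices, and it can afford only a small fraction of inner ones. We also do not know whether a base below 2 can be achieved deterministically or in polynomial space.

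## A Additional details of the randomized algorithm

### A.1 Proof of Lemma 3

In characteristic 2, $\det D$ is the sum of the products $\prod_u D_{u,\pi(u)}$ over all bijections $\pi\colon V\setminus T\to V\setminus S$. For a bijection with a nonzero product, draw the arcs $u\to\pi(u)$. They form an $(S,T)$-linkage directed from $S$ to $T$, together with disjoint directed cycles that cover the remaining vertices.

Suppose that one of these cycles has at least three vertices. Fix an order on $V$, and reverse the cycle containing the first vertex that lies on such a cycle. This gives a different bijection with the same product, because both directions of an edge have the same weight. Applying the operation twice restores $\pi$. All these terms therefore cancel in pairs.

In the remaining terms, every cycle is a fixed point or runs back and forth along one edge. Hence

$$
\det D=\sum_{(\mathcal P,\mu)}\ \prod_{e\in E(\mathcal P)}w_e\ \prod_{e\in\mu}w_e^2,
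$$

where $\mathcal P$ ranges over the $(S,T)$-linkages and $\mu$ over all matchings of $G-V(\mathcal P)$.

The variable $t_i$ has exponent 1 exactly when $e_i\in E(\mathcal P)$. So $\Phi$ collects the pairs $(\mathcal P,\mu)$ with $K\subseteq E(\mathcal P)$, which proves (a).

The exponents of the variables $x_e$ determine both $\mathcal P$ and $\mu$, so no further cancellation occurs. The exponent of $z$ is $\ell(\mathcal P)+2\ell(\mu)\ge\ell^*$, with equality for a shortest $\mathcal P$ and $\mu=\emptyset$. Finally, every entry of $D$ has degree at most 1 in $x$. This proves (b). ∎

### A.2 Finite field calculations

Let $d$ be the smallest number of the form $2\cdot3^j$ with $2^d\ge2^{k+5}n^6W$. Then $d=O(k+\log(nW))$. The polynomial $\xi^d+\xi^{d/2}+1$ is the cyclotomic polynomial of order $3^{j+1}$. It is irreducible over $\mathbb F_2$, because 2 is a primitive root modulo every power of 3.

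We represent $\mathbb F$ by the residues modulo this polynomial. Addition, multiplication, inversion, and uniform sampling then take time polynomial in $d$.

### A.3 Recovering the solution

The first test gives $\ell^*$. We then process the edges outside $K$ one at a time. For an edge $e$, we test the current graph without $e$, and we delete $e$ permanently if the answer is again $\ell^*$. This takes at most $|E|+1\le n^2$ tests.

Suppose that all tests are correct. The final graph then contains a feasible linkage $\mathcal P$ of length $\ell^*$. If it also contained an edge $e\notin E(\mathcal P)$, then $\mathcal P$ would have been present when $e$ was tested, and $e$ would have been deleted. The remaining edges are thus exactly those of $\mathcal P$.

Before returning them, we check that they form an $(S,T)$-linkage containing $K$. If this check or one of the tests fails, we report "no solution". The algorithm therefore never returns an infeasible answer.
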